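\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,cite}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\re}{\operatorname{re}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\Large\bf Separation of variables for the twisted quantum $SL(n,\C)$ spin magnet: spectrum and completeness}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We solve, for every $n$, the spectral problem of the closed $SL(n,\C)$ spin magnet with arbitrary unitary principal series representations in $N\ge2$ sites and a twist with distinct eigenvalues. The transfer matrices are commuting normal operators. At fixed Cartan charges their spectrum is discrete and simple. It consists exactly of the polynomials for which the Baxter equations have a single-valued square integrable solution. A unitary transformation takes the eigenfunctions to Slater determinants built from this solution.
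\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Spin magnets with principal series representations have no reference state, and the main tool for them is Sklyanin's separation of variables (SoV)~\cite{S3,S5}. For the $SL(2,\C)$ magnet of high-energy QCD~\cite{Lip,FK} the representation of separated variables was constructed in~\cite{DKM}, and its unitarity was proved in~\cite{Man}. Quantization conditions for the Baxter equation were proposed in~\cite{dVL,DKKM}. Their twisted versions are now used in fishnet field theories~\cite{CGL2,BEGR}.

For higher rank the algebraic scheme goes back to~\cite{S3,Smi}. It is well developed for highest weight representations~\cite{GLS,MN,RV,CGL1}. Much less is known for the principal series. The $Q$-operators were introduced in~\cite{DM1}. Derkachov and Valinevich~\cite{DV} found eigenfunctions of Sklyanin's $B$-operator for $n=3$, and left open their orthogonality, the measure and completeness.

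These constructions are steps towards the diagonalization of the transfer matrices. To finish that task one has to show that the transfer matrices have a joint spectral decomposition, to find a necessary and sufficient quantization condition, and to prove that the separated wave functions are complete. As far as we know, this has not been done rigorously even for $n=2$. The closest results concern the $SL(2,\C)$ Gaudin model, where single-valuedness was proposed as the quantization condition in~\cite{Tes}. Etingof, Frenkel and Kazhdan~\cite{EFK} proved that its spectrum is simple and embeds into the set of real opers. Ambrosino and Teschner~\cite{AT} obtained the converse by SoV.

Here we carry out the whole program for all $n\ge2$ and $N\ge2$. The representations and the inhomogeneities are arbitrary unitary ones, so the homogeneous chain is included. The twist must have distinct eigenvalues, so the untwisted chain is not covered. The result is stated in Section~\ref{s:main}.

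The proof has two main parts. First, we write the Baxter operator as a noncommutative determinant of size $nN$, delete one row, and run the Euclidean algorithm on what is left. Each step of the algorithm is a unitary map between representations of nilpotent groups, and the last representation is the space of antisymmetric functions of the separated variables. Second, we prove that a $Q$-operator is bounded and deduce from this that the transfer matrices are normal.

Several ideas are borrowed. The determinant is Talalaev's~\cite{Tal,CF}, and its relation to the magnet is a form of the relation between Yangians and $W$-algebras~\cite{RS}. The reduction of the rank is modelled on the Fourier transforms of Drinfeld and Laumon~\cite{Lau}, whose connection with SoV was noticed in~\cite{Fr}. Determinants of operators, and the orthogonality relations they produce, appear in~\cite{SZ,BT,CGL1}. Our $Q$-operator is a variant of those in~\cite{DM1,DM3}. Bounded integral operators were used to control the hamiltonians in~\cite{EFK}.

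Section 2 describes the model and the theorem. Section 3 treats the one-dimensional Baxter equation. The unitary transformation is built in Section 4 and the $Q$-operator in Section 5. Section 6 combines them.

\section{$SL(n,\C)$ magnet: the model and the main result}

\subsection{Principal series and transfer matrices}

An exponent is a pair $(\alpha,\bar\alpha)$ with $\alpha-\bar\alpha\in\Z$. We put $[z]^\alpha=z^\alpha\bar z^{\bar\alpha}$ and $\re\alpha=\mathrm{Re}(\alpha+\bar\alpha)$. An integer shift $\alpha+1$ does not change $\bar\alpha$. An exponent is unitary if $\re\alpha=0$. It is then determined by $\alpha\in\mathbb U=\frac12\Z+i\mathbb R$.

It is convenient to use $G=GL(n,\C)$. Let $V(\sigma)$ be the space of smooth functions on $G$ with
\[
f(gb)=f(g)\prod_{i=1}^n[b_{ii}]^{\sigma_i}|b_{ii}|^{2i-n-1}
\]
for upper triangular $b$. For unitary $\sigma_i$ this is the unitary principal series~\cite{Kn}. Its norm is the $L^2$ norm on $U(n)$ or, up to a constant, on the lower unitriangular matrices. The $L$-operator and its right counterpart are
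\[
L(u)_{ij}=u\delta_{ij}+E_{ji},\qquad \mathcal L(u)_{ij}=u\delta_{ij}-D_{ji},
\]
where $E_{ji}=-\sum_kg_{ik}\,\partial/\partial g_{jk}$ and $D_{ji}=\sum_kg_{kj}\,\partial/\partial g_{ki}$. On $V(\sigma)$ we have $D_{ij}=0$ for $i<j$ and $D_{ii}=\sigma_i+i-\frac{n+1}2$.

Let $A$ be the antisymmetrizer in $(\C^n)^{\otimes a}$. The matrix of quantum minors is
\[
L^{\wedge a}(u)=A\,L^{(1)}(u+\tfrac{a-1}2)\,L^{(2)}(u+\tfrac{a-3}2)\cdots L^{(a)}(u-\tfrac{a-1}2)\,A .
\]
For solutions of the Yang--Baxter relation the left factor $A$ may be omitted, and the minors of a product over different sites are the products of the minors~\cite{Mol}. For a matrix $u+J$ the expression above is a combination of the $AJ^{(1)}\cdots J^{(k)}A$. Hence it does not change if we reverse the order of the shifts, or the order of the operator factors. In particular
\begin{equation}\label{body}
L^{\wedge a}(u)f=\wedge^ag\;\big(\mathcal L^{\wedge a}(u)f\big)\,\wedge^ag^{-1},
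\end{equation}
since this holds at $g=1$ and both sides are covariant.

Fix $N\ge2$ and unitary parameters $\sigma^{(1)},\dots,\sigma^{(N)}$. Adding a constant to $\sigma^{(s)}$ shifts $u$ in the site $s$, so the inhomogeneities are included. Let $\HH$ be the Hilbert tensor product of the $V(\sigma^{(s)})$, and let $\HH^\infty\subset\HH$ consist of the smooth functions on $G^N$. Fix a twist $K=\mathrm{diag}(\kappa_1,\dots,\kappa_n)$ with distinct $\kappa_i\in\C^\times$. The transfer matrices are
\[
t_a(u)=\tr\big(\wedge^aK\;L_N^{\wedge a}(u)\cdots L_1^{\wedge a}(u)\big).
\]
We have $t_0=1$ and $t_n(u)=\det K\prod_{s,i}(u-\sigma^{(s)}_i)$. Moreover
\begin{equation}\label{lead}
t_a(u)=\mathsf e_a\,u^{aN}+\Big(\sum_i\kappa_i\frac{\partial\mathsf e_a}{\partial\kappa_i}E_{ii}\Big)u^{aN-1}+\dots,
\end{equation}
where $\mathsf e_a$ is the elementary symmetric function of the $\kappa_i$ and $E_{ii}$ are the global Cartan generators. As the $\kappa_i$ are distinct, the $E_{ii}$ are linear combinations of coefficients of the $t_a$. Their joint spectrum is
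\[
\mathcal X=\Big\{\chi\in\mathbb U^n:\ \sum\chi_i=-\sum\sigma_i^{(s)}\Big\}.
\]
The antiholomorphic transfer matrices $\bar t_a$ are built with the complex conjugate twist. On $\HH^\infty$ one has $t_a(u)^\dagger=(-1)^{aN}\bar t_a(-u^*)$.

Let $w_0$ be the matrix reversing the order of the basis. The {\it mirror map} $g_s\mapsto(g_{N+1-s}^{t})^{-1}w_0$ takes the magnet to a magnet of the same kind, and takes $t_a(u)$ to $\pm t_a(-u)$.

\subsection{Formulation of the result}\label{s:main}

Let $z\in\C^\times$ and $\theta=z\partial_z$. Define the Baxter operator
\begin{equation}\label{B}
\B=\sum_{b=0}^n(-1)^bz^{b-1}\,t_{n-b}\big(\theta+\tfrac b2\big)=\sum_jH_j\otimes R_j .
\end{equation}
Here the $R_j$ are distinct monomials $z^d\theta^k$. The hamiltonians $H_j$ span the same space as the coefficients of the $t_a$. Some of them are constants. Put
\[
M=nN,\qquad \Pi=\{(d,k)\in\Z_{\ge0}^2:\ (d+1)N+k\le M-2\}.
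\]
The number of separated variables will be $p=|\Pi|=\frac12(n-1)(M-2)$.

Let $\mathcal T_\chi$ be the set of tuples of polynomials $\tau=(\tau_0,\dots,\tau_n)$ with $\tau_0=1$ and $\tau_n=t_n$, whose two leading terms are given by~\eqref{lead} with $E_{ii}=\chi_i$. It is an affine space of dimension $p$. Substituting $\tau_a$ for $t_a$ in~\eqref{B} gives an ordinary differential operator $\B_\tau$ of order $M$. Its transpose with respect to $d^2z$ is
\begin{equation}\label{Bt}
\B^t_\tau=\sum_b(-1)^bz^{b-1}\tau_{n-b}\big(-\theta-\tfrac b2\big).
\end{equation}
The formal adjoint $\B_\tau^\dagger$ is the complex conjugate of $\B^t_\tau$. Up to a sign it is the antiholomorphic Baxter operator in the variable $(-1)^N\bar z$. Let $\Sigma_\chi$ be the set of $\tau\in\mathcal T_\chi$ for which the equations
\begin{equation}\label{quant}
\B_\tau Q=0,\qquad \B_\tau^\dagger Q=0\qquad\text{on }\C^\times
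\end{equation}
have a nonzero solution $Q=Q_\tau\in L^2(\C)$.

\medskip\noindent{\bf Theorem.} {\it
\begin{enumerate}
\item[(i)] The closures of the operators $H_j|_{\HH^\infty}$ are normal, and their spectral projections commute.
\item[(ii)] For every $\chi\in\mathcal X$ the set $\Sigma_\chi$ is closed and discrete, and $Q_\tau$ is unique up to a factor. The functions
\begin{equation}\label{slater}
\Phi_\tau(z_1,\dots,z_p)=\det\big[z_i^d\,\theta_i^k\,Q_\tau(z_i)\big]_{1\le i\le p,\ (d,k)\in\Pi},\qquad\tau\in\Sigma_\chi,
\end{equation}
form an orthogonal basis of $\mathcal F=\wedge^pL^2(\C)$.
\item[(iii)] There is a unitary operator $\mathcal U:L^2(\mathcal X)\otimes\mathcal F\to\HH$ such that $\mathcal U^{-1}t_a(u)\,\mathcal U$ is the direct integral over $\chi$ of the operators $\Phi_\tau\mapsto\tau_a(u)\Phi_\tau$.
\end{enumerate}}

The Mellin transform turns~\eqref{quant} into the usual difference equations of order $n$. For $n=2$ it turns~\eqref{slater} into a product of $Q$-functions times the Vandermonde determinant, whose squared modulus is the Sklyanin measure. For $n\ge3$ the operator $\det[z_i^d\theta_i^k]$ takes the place of this determinant.

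\section{The Baxter equation}

Near $0$ we use the coordinate $\log z$, and near $\infty$ the coordinate $\zeta=z^{1/N}$. In these coordinates $\B_\tau$ and $\B^t_\tau$ are proportional to $\partial^M$ plus lower terms with bounded holomorphic coefficients. So for a solution of either equation in~\eqref{quant}, all derivatives in a unit disc are bounded by any Sobolev norm in the doubled disc. We call this the interior estimate. In Proposition~\ref{ode} the vector $\chi$ may be complex.

\begin{prop}\label{ode}
Let $Q\ne0$ solve~\eqref{quant}, be square integrable near $0$, and grow at most polynomially at $\infty$.

(a) For some $r$ and all $j,k$,
\begin{equation}\label{est}
\theta^j\bar\theta^kQ=O(|\log|z||^r)\ \text{ at }0,\qquad
\theta^j\bar\theta^kQ=O(|z|^{(j+k+1-M)/N})\ \text{ at }\infty .
\end{equation}
In particular $z^d\theta^kQ\in L^2(\C)$ for $(d,k)\in\Pi$.

(b) No nonzero holomorphic or antiholomorphic differential operator of order less than $M$ annihilates $Q$. Thus $Q$ determines $\tau$, and $\tau$ determines $Q$ up to a factor.

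(c) The functions $z^d\theta^kQ$, $(d,k)\in\Pi$, form a basis of
$\mathcal K_\tau=\{F\in L^2(\C):\B^\dagger_\tau F=0\text{ on }\C^\times\}$.
\end{prop}

\begin{proof}
Locally $Q=\sum c_{\alpha\beta}\,q_\alpha\overline{q'_\beta}$, where $q_\alpha$ and $q'_\beta$ are bases of holomorphic solutions for $\B_\tau$ and $\B_\tau^t$.

(a) The point $0$ is regular singular, with exponents $\pm\sigma^{(s)}_i$. So the single-valued function $Q$ is a convergent series in $[z]^\alpha\log^l|z|$, with $l$ bounded and $\alpha\in\mathbb U$. For such terms $\re\alpha\in\Z$, and square integrability excludes $\re\alpha<0$. This is the first estimate.

At $\infty$ the characteristic equation $\prod_i(\kappa_i\lambda^N-1)=0$ has $M$ distinct roots $\lambda_\alpha$. Therefore every ray in the $\zeta$-plane lies in a sector of opening greater than $\pi$ in which we can choose
\[
q_\alpha\sim e^{N\lambda_\alpha\zeta}\zeta^{\mu_\alpha},\qquad q'_\alpha\sim e^{-N\lambda_\alpha\zeta}\zeta^{\mu'_\alpha}.
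\]
These asymptotics can be differentiated and are locally uniform in $\tau$~\cite{Sib}. Expressing $q'_\alpha$ by Wronskians of the $q_\beta$ gives $\mu_\alpha+\mu'_\alpha=1-M$. Each term $c_{\alpha\beta}q_\alpha\overline{q'_\beta}$ is a combination of derivatives of $Q$ in $\zeta,\bar\zeta$ with bounded coefficients, so it grows at most polynomially. For $\alpha\ne\beta$ the sector contains a ray on which $\mathrm{Re}(\lambda_\alpha-\lambda_\beta)\zeta>0$, whence $c_{\alpha\beta}=0$. The diagonal terms give the second estimate.

(b) Let $m$ be the rank of $(c_{\alpha\beta})$, and let $W=\det(\theta^j\bar\theta^kQ)_{0\le j,k<m}$. Locally $W$ is the product of a nonzero holomorphic function and a nonzero antiholomorphic one. So $\log|W|$ is subharmonic, and by~\eqref{est} it extends subharmonically across $0$. At infinity $W=O(|z|^{m(m-M)/N})$. A subharmonic function on $\C$ that is bounded above is constant. Hence $m=M$ and $|W|$ is a nonzero constant.

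A holomorphic operator annihilating $Q$ now annihilates all the $q_\alpha$, and similarly for an antiholomorphic one. This gives the first claim. Since $\B_\tau-\B_{\tau'}$ has order less than $M$, the function $Q$ determines $\tau$. Two independent solutions for one $\tau$ would have a nonzero combination of rank less than $M$.

(c) The listed functions are independent by (b), and they lie in $\mathcal K_\tau$. Any $F\in\mathcal K_\tau$ is locally a combination of the $\overline{q'_\beta}$ with holomorphic coefficients. So $F=\sum_{j<M}f_j(z)\theta^jQ$ with $f_j$ holomorphic on $\C^\times$. Apply $\bar\theta^k$, $k<M$, and solve for the $f_j$ by Cramer's rule.

By the interior estimate $\bar\theta^kF\in L^2$ near $0$. Then~\eqref{est} shows that the $f_j$ have at most poles there. So $F$ has an expansion as in (a), its derivatives $\bar\theta^kF$ grow logarithmically, and the $f_j$ are regular at $0$. Near $\infty$ we have $|z|^{-k/N}\bar\theta^kF\in L^2$, which gives $|z|^{(j+1-M)/N}f_j\in L^2$. Thus $f_j$ contains only the powers $z^d$ with $(d,j)\in\Pi$.
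\end{proof}

By (c), $\Phi_\tau$ spans the line $\wedge^p\mathcal K_\tau$. From now on we normalize it by $\|\Phi_\tau\|=1$.

\begin{prop}\label{orth}
(a) The $\Phi_\tau$, $\tau\in\Sigma_\chi$, are mutually orthogonal.

(b) Let $\tau^{(l)}\in\Sigma_{\chi_l}$, $\chi_l\to\chi$ and $\tau^{(l)}\to\tau$. Then $\tau\in\Sigma_\chi$, and a subsequence of $\Phi_{\tau^{(l)}}$ converges in $\mathcal F$ to $\Phi_\tau$ up to a phase.

Consequently, the number of points of $\Sigma_\chi$ in a given bounded set is bounded uniformly in $\chi$.
\end{prop}

\begin{proof}
(a) For $\tau\ne\tau'$ the function $F'=\B_\tau Q_{\tau'}=(\B_\tau-\B_{\tau'})Q_{\tau'}$ is a nonzero element of $\mathcal K_{\tau'}$. Let $F\in\mathcal K_\tau$. Let $\psi_R$ be a cutoff equal to $1$ for $R^{-1}<|z|<R$ and varying in the two adjacent dyadic annuli. Then $\langle F,\psi_RF'\rangle=-\langle F,[\B_\tau,\psi_R]Q_{\tau'}\rangle$. By~\eqref{est} the inner annulus contributes $O(R^{-1}\log^{2r}R)$. On the outer annulus $[\B_\tau,\psi_R]Q_{\tau'}=O(R^{-1})$ has bounded $L^2$ norm, while the norm of $F$ tends to zero. So $F'\perp\mathcal K_\tau$, and the Gram determinant $\langle\Phi_\tau,\Phi_{\tau'}\rangle$ vanishes.

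(b) Normalize the matrices $(c_{\alpha\beta})$ at $z=1$ and take a convergent subsequence. The solutions converge locally to a nonzero solution of~\eqref{quant}. The exponents at $0$ and the roots $\lambda_\alpha$ do not depend on $\tau$. So the local bases used in Proposition~\ref{ode} can be taken continuous in $\tau$, and~\eqref{est} holds uniformly. Dominated convergence completes the proof of (b). Finally, orthonormal subsets of a compact set have bounded size.
\end{proof}

\section{Representation of separated variables}

\subsection{Determinants over the loop algebra}

Fix $m\ge2$. The algebra $gl_m[t,t^{-1}]$ is spanned by elements $X_{ij}=X_{i+m,j+m}$, $i,j\in\Z$, where $X_{i,j+rm}=e_{ij}t^r$. We allow one residue class modulo $m$ to be {\it deleted}, and call the other integers {\it rows}. Only the $X_{ij}$ whose first index is a row are used. Those with $i<j$ span a Lie algebra $\n$. In all our representations $X_{ij}=0$ for large $j-i$, so we treat $\n$ as a finite-dimensional nilpotent algebra.

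A {\it window} $I$ is a set of $m$ consecutive integers. Let $i_1<\dots<i_k$ be its rows. Take Grassmann variables $\xi_j$, $j\in I$, with derivatives $\partial_j$, and put $\xi_{j+rm}=z^r\xi_j$. Define
\[
\omega_i(\theta)=\theta\,\xi_i-\sum_{j\ge\min I}X_{ij}\xi_j,\qquad
\Omega_I=\omega_{i_1}(\theta+k-1)\cdots\omega_{i_k}(\theta).
\]
The commutation relations give, for $i,j,l\in I$,
\begin{equation}\label{manin}
\omega_i(\theta+1)\,\omega_l(\theta)=-\omega_l(\theta+1)\,\omega_i(\theta),\qquad
[X_{ij}+\xi_i\partial_j,\ \omega_l]=\delta_{jl}\,\omega_i .
\end{equation}
Hence the components of $\Omega_I$ in the variables $\xi_j$, $j\in I$, span a space invariant under $\mathrm{ad}\,X_{ij}$ for $i,j\in I$.

Attach to the rows periodic parameters $\rho_i\in\mathbb U$, and put $\lambda_{i_l}=\rho_{i_l}+k-l$. We reduce $\Omega_I$ modulo the left ideal generated by $X_{ii}-\lambda_i$ and by $X_{ij}$ with $j<i$ in $I$. Let $v$ be the product of the factors to the right of $\omega_i$. By~\eqref{manin}, $\xi_jX_{ij}v\equiv\xi_i\xi_j\partial_jv$ for $j<i$, and $\xi_iX_{ii}v\equiv\lambda_i\xi_iv$. So $\Omega_I$ reduces to
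\begin{equation}\label{Om}
\Omega^\rho=\overrightarrow{\prod_{\text{rows }i\in I}}\Big(\xi_i(\theta-\rho_i-\mathsf N_i)-\sum_{j>i}X_{ij}\xi_j\Big)\cdot1,
\qquad\mathsf N_i=\sum_{j\in I,\ j<i}\xi_j\partial_j .
\end{equation}

\begin{lemma}\label{window}
Up to signs and left factors $z^r$, the components of $\Omega^\rho$ do not depend on the window.
\end{lemma}

\begin{proof}
Compare $I=\{1,\dots,m\}$ with $I'=I+1$. For a common row $i$ write
\[
\omega_i=\zeta_i-(X_{i1}+zx_i)\,\xi_1,\qquad\omega_i'=\zeta_i-x_i\,\xi_{m+1},
\]
where $\zeta_i(\theta)$ contains only $\xi_2,\dots,\xi_m$. Build both products from the right, placing the row $1$ or $m+1$ rightmost if it is present. After $l$ common rows denote the reduced products by $P_l+\xi_1S_l$ and $P'_l+\xi_{m+1}S'_l$. We omit the index of the $l$-th row.

Suppose that $1$ is a row. Then $P_0'=zP_0$ and $S_0-S_0'=1-k$. In $I'$ the $\lambda_i$ of the common rows are larger by one, and we absorb this into $\theta$. Moving $X_{i1}$ to the right by~\eqref{manin} gives
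\begin{align*}
P_l&=\zeta(\theta+l)P_{l-1},&S_l&=-\zeta(\theta+l-1)S_{l-1}-zxP_{l-1}+(-1)^lA_l,\\
P'_l&=\zeta(\theta+l-1)P'_{l-1},&S'_l&=-\zeta(\theta+l-1)S'_{l-1}-xP'_{l-1}.
\end{align*}
Here $A_0=1$ and $A_l=\zeta(\theta+l-1)A_{l-1}$; this term comes from the commutator with $\omega_1$. By induction $P'_l=zP_l$ and $S_l-S'_l=(-1)^l(l+1-k)A_l$. The difference vanishes at $l=k-1$.

Suppose that $1$ is deleted. Then $P_0=P_0'=1$ and $S_0=S_0'=0$. In the first line the term $A_l$ is absent and $\theta$ is replaced by $\theta-1$. Hence $P_l=P'_l$ and $S_l=zS'_l$.
\end{proof}

Let $\pi$ be a unitary representation of $\exp\n$. The $X_{ij}$ act in it as holomorphic generators. A {\it solution} in $\pi$ is a distribution $\Lambda$ on $\C^\times$, with values in the Hilbert space of $\pi$, such that $\Omega^\rho\Lambda=0$ after pairing with any smooth vector. By Lemma~\ref{window} this notion does not depend on the window.

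\subsection{Permutation of rows}

Cut the window into consecutive blocks. Let $\LL$ be the group of invertible block diagonal matrices whose deleted row is that of the unit matrix. Let $\LL^-$ and $\LL^+$ be its lower triangular and upper unitriangular subgroups. The $X_{ij}\in\n$ outside the blocks span an ideal $\n^0$, which is normalized by $\LL$.

Let $\pi^0$ be a unitary representation of $\exp\n^0$. Consider functions on $\LL$ with values in its space. The group $\LL$ acts on them by left translations, and $X\in\n^0$ acts at the point $l$ as $\pi^0(l^{-1}Xl)$. Restricting to $\LL^+$ we get the induced representation $\mathrm{Ind}\,\pi^0$ of $\exp\n$.

Since $\lambda_i\in\mathbb U$, there is a character of $\LL^-$ with two properties. The functions $F$ that are left equivariant under it satisfy $X_{ii}F=\lambda_iF$, and $|F|^2$ is a density on $\LL^-\backslash\LL$. Every $\Lambda\in\mathrm{Ind}\,\pi^0$ extends to such a function $F$ almost everywhere. Right translations of $F$ preserve its norm in $L^2(\LL^+)$.

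\begin{lemma}\label{chart}
If $\Lambda$ is a solution in $\mathrm{Ind}\,\pi^0$, then $\Omega^\rho F=0$ on all of $\LL$. Hence right translation by $w\in\LL$ is a unitary map which takes solutions in $\mathrm{Ind}\,\pi^0$ to solutions in $\mathrm{Ind}(\pi^0\circ\mathrm{Ad}\,w^{-1})$.
\end{lemma}

\begin{proof}
Reduce $\Omega_I$ only modulo the $X_{ij}$ with $j$ in an earlier block than $i$. The result acts on $F$ as $\Omega^\rho$, and its components span an $\mathrm{Ad}\,\LL$-invariant space. So $\Omega^\rho F$ is an $\LL^-$-equivariant distribution. It vanishes on $\LL^-\LL^+$ if and only if its restriction $\Omega^\rho\Lambda$ to $\LL^+$ vanishes.

The sets $\LL^-\LL^+w$ cover $\LL$ as $w$ runs over the permutations of rows inside the blocks. Right translation changes only $\pi^0$. So it suffices to pass from $\LL^-\LL^+s$ to $\LL^+$, where $s$ transposes two neighbouring rows $i<i'$.

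The part of $\LL^+$ outside $\LL^-\LL^+s$ is the hyperplane $x=0$, where $x=l_{ii'}$. Among the generators of $\n$ only $X_{ii'}$ differentiates functions of $x$, and it occurs in only one factor of~\eqref{Om}. Therefore $[\Omega^\rho,\psi(x)]=(\partial_x\psi)\,\Omega'$ with $\Omega'$ independent of $\psi$. Choose cutoffs $\psi_\varepsilon(x)$ which vanish near $0$, tend to $1$ boundedly, and satisfy $\|\partial_x\psi_\varepsilon\|_{L^2(\C)}\to0$. Test the equation on $\psi_\varepsilon f$, where $f\in C_c^\infty(\LL^+)$ takes values in smooth vectors. Since $F$ is square integrable, the limit is the equation tested on $f$. Such $f$ form a dense invariant subspace, so they are dense among the smooth vectors~\cite{Pou}.
\end{proof}

\subsection{Reduction to a single row}

A {\it chain} is a sequence of real numbers $y_0>y_1>\dots>y_k$, distinct modulo $1$, such that $y_a-y_{a+1}=\gamma$ for all $a\ge2$, where $0<\gamma<1$. Put $m=k+1$. Number the points of $\bigcup_a(y_a+\Z)$ by integers in increasing order. Let $j_a$ be the number of $y_a$, and delete the class of $j_0$. Then $\n$ is spanned by the elements
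\[
Y^r_{ab}=X_{j_a,\,j_b+rm}\qquad\text{with }a\ge1,\quad y_a<y_b+r .
\]
Define a functional by $\beta(Y^r_{ab})=\delta_{r0}\delta_{a,b+1}$. Let $\pi_y$ be the irreducible representation which Kirillov's theory attaches to $2\,\mathrm{Im}\,\beta$. Let $2r(y)$ be the rank of the form $\beta([\cdot,\cdot])$ on $\n$, and put $p(y)=\sum_a\lfloor y_0-y_a\rfloor$.

We use two standard facts~\cite[Sections 2.2, 2.5]{CG}. Let $\n'\subset\n$ be a subalgebra of codimension $d$, and let $\pi'$ be attached to $\beta|_{\n'}$.
\begin{itemize}
\item[(K1)] If the rank of the form on $\n'$ is $2r(y)-2d$, then $\pi_y\simeq\mathrm{Ind}\,\pi'$.
\item[(K2)] If this rank is $2r(y)$, then the restriction of $\pi_y$ is equivalent to $\pi'$.
\end{itemize}

\begin{prop}\label{euclid}
Let $p=p(y)\ge1$. Then $r(y)\ge p$. If $r(y)=p$, then for every $\rho$ there is a unitary map $U$ from $\wedge^pL^2(\C)$ onto the space of $\pi_y$ such that $\phi\mapsto U(\phi\wedge\Xi)$ is a solution for every $\Xi\in\wedge^{p-1}L^2(\C)$.
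\end{prop}

\begin{proof}
We use induction on $k$ and, for fixed $k$, on $j_0-j_1$.

{\it Case 1: $k=1$.} Let $i$ be a row. Put $A_r=X_{i,i+2r}$ for $r\ge1$ and $B_r=X_{i,i+1+2r}$ for $r\ge0$. Then $[A_r,B_l]=B_{r+l}$ and $\beta(B_r)=\delta_{rp}$. So $r(y)=p$, and $\pi_y$ acts on functions of the monic polynomial $B(z)=\sum_{r\le p}B_rz^r$, with $A_r=\sum_lB_{r+l}\,\partial/\partial B_l$. With $A(z)=\sum A_rz^r$ the equations read
\[
B(z)\Lambda=0,\qquad(\theta-\rho-A(z))\Lambda=0 .
\]
In terms of the roots $z_i$ of $B$ put
\[
U\Phi=c\,\Phi(z_1,\dots,z_p)\prod_i[z_i]^\rho\prod_{i<j}(z_i-z_j)^{-1}.
\]
This map is unitary for a suitable $c$. The distribution $\Lambda[\phi]=U(\phi\wedge\Xi)$ acts on a test function $f$ by
\[
\int\Lambda(z)f\,dB=[z]^\rho\int f\big((\,\cdot-z)q\big)\,\overline{q(z)}\,h(q)\,dq .
\]
Here $q$ runs over the monic polynomials of degree $p-1$, and $h\in L^2$ is determined by $\Xi$. The first equation is now clear. The vector field $A(z)$ is divergence free, and $A(z)B(w)=z\frac{B(z)-B(w)}{z-w}$. For $B(w)=(w-z)q(w)$ this equals $-\theta B(w)$. The second equation follows, because $\theta$ does not act on $\overline{q(z)}$.

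{\it Case 2: $k\ge2$ and $j_0-j_1=1$.} The chain $y'=(y_1,\dots,y_k)$ has $p(y')=p$. Its algebra is the subalgebra of $\n$ with $a\ge2$ and $b\ge1$. Hence $r(y)\ge r(y')\ge p$. If $r(y)=p$, then $\pi_y$ restricts to $\pi_{y'}$ by (K2).

The $X_{ij_0}$ with $i<j_1$ span an ideal on which $\beta=0$, so they act by zero. Take the window beginning at $j_1$. Then all factors of~\eqref{Om} after the first one form the operator $\Omega^\rho$ of the chain $y'$. So solutions in $\pi_{y'}$ are solutions in $\pi_y$.

{\it Case 3: $k\ge2$ and $j_0-j_1>1$.} The first non-deleted point after $y_1$ has the form $y_a+r$ with $a\ge2$, and it is less than $y_0$. Between these two points there may be one deleted point $y_0-r'$, with $r'\ge1$. We reverse the order of these two or three points by increasing $y_1$ and, if the deleted point is present, $y_0$. The new chain $y'$ has smaller $j_0-j_1$. It also has $p(y')=p$: when the deleted point is present, $\lfloor y_0-y_1\rfloor$ drops by one and $\lfloor y_0-y_a\rfloor$ grows by one.

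Let the two or three points form one block, and let the other blocks be single points. Then $\n^0$ is the intersection of the algebras of $y$ and $y'$. The table lists the remaining generators $Y$ of these algebras. The lines with $r'$ occur only when the deleted point is present. The element $Y^\vee$ satisfies $\beta([Y^\vee,Y])=\pm1$, and it is orthogonal to all other $Y^l_{bc}$ with $b\ge1$.
\[
\begin{array}{c|l|l}
\text{chain}&\ Y&\ Y^\vee\\ \hline
y&Y^{r}_{1a}&Y^{-r}_{a0}\rule{0pt}{13pt}\\[2pt]
y&Y^{-r'}_{10}&\sum_{b\ge1}Y^{r'}_{bb}\\[2pt]
y'&Y^{-r}_{a1}&\sum_{b\ge2}Y^{r}_{b,\,b+a-2}\\[2pt]
y'&Y^{-r-r'}_{a0}&\sum_{b\ge1}Y^{r+r'}_{b,\,b+a-1}
\end{array}
\]
All the $Y^\vee$ lie in $\n^0$. For the first two this is clear. For the third, $y_a+r>y_2$ gives $r>(a-2)\gamma$. For the fourth we then have $r+r'>(a-1)\gamma$, and $y_1<y_a+r+r'$ holds in both chains.

So for both chains the rank exceeds the rank on $\n^0$ by twice the codimension. Hence $r(y)=r(y')$, and by (K1) both representations are induced from the same $\pi^0$. The two numberings differ by the transposition of the two rows of the block. Lemma~\ref{chart} gives a unitary map from $\pi_{y'}$ to $\pi_y$ which preserves solutions.
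\end{proof}

\subsection{Application to the magnet}

Take $m=M$, and $N$ blocks of size $n$ with indices $(s,a)$. Put $K'=(-1)^NK^{-1}$, $g_{N+1}=K'g_1$ and $\rho_{(s,a)}=-\sigma_a^{(s)}$. The algebra $\n$ acts on functions on $G^N$ by
\begin{equation}\label{real}
X_{(s,b),(s,a)}=-D^{(s)}_{ab},\qquad X_{(s,b),(s+1,a)}=(g_s^{-1}g_{s+1})_{ba}.
\end{equation}
The other generators act by zero.

\begin{lemma}\label{top}
If no class is deleted, then $\Omega^\rho$ acts on the principal series as a nonzero constant multiple of $z\B^t\prod_j\xi_j$.
\end{lemma}

\begin{proof}
As in Lemma~\ref{chart}, we reduce $\Omega_I$ only between the blocks. Up to a sign it becomes the ordered product over $(s,b)$ of
\[
\sum_a\xi_{s,a}\,\mathcal L_s\big(-\theta+\mathsf N_{(s,1)}+b-\tfrac{n+1}2\big)_{ba}+\nu_{s,b},\qquad\nu_s=g_s^{-1}g_{s+1}\,\xi_{s+1}.
\]
The components of $g_{N+1}\xi_{N+1}=zK'g_1\xi_1$ anticommute with all these factors. Indeed, the shift of $\theta$ is cancelled by $\mathsf N_{(s,1)}$ if $s>1$, and by the action of $D^{(1)}$ on $g_1$ if $s=1$. We move these components to the far left and treat them as constants. The operators $\mathsf N$ then act by zero.

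By~\eqref{manin} the product over one block is antisymmetric in its rows. To find the coefficient of a monomial of degree $l$ in $\nu_s$, put the corresponding $l$ rows last. Since $D_{ab}\nu_{s,c}=-\delta_{ac}\nu_{s,b}$, differentiation can only move the index of a $\nu$ to an earlier row. So the last $l$ rows contribute their own $\nu$, undifferentiated. The first $n-l$ rows give a row of $\mathcal L_s^{\wedge(n-l)}(-\theta-\frac l2)$.

By~\eqref{body} we have obtained the Laplace expansion of the determinant of the linear forms $L_sx_s+x_{s+1}$, where $x_s=g_s\xi_s$ and $x_{N+1}=zK'x_1$. In it the minors of size $n-l$ are replaced by quantum minors at $-\theta-\frac l2$, and $z$ stands on the left. For commuting entries the determinant is $\pm\det K^{-1}\det(KL_N\cdots L_1-z)$. Its expansion is linear in the minors of each site, so we get~\eqref{Bt}.
\end{proof}

Let $T$ be the group of diagonal matrices with first entry $1$. The Fourier transform identifies $L^2(T)$ with $L^2(\mathcal X)$.

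\begin{prop}\label{sov}
There is a $T$-equivariant unitary map $\mathcal U:L^2(T)\otimes\mathcal F\to\HH$ such that, in the sense of distributions on $G^N$,
\begin{equation}\label{sovrel}
\sum_jH_j\,\mathcal U\big(\varphi\otimes(R_j\phi\wedge\Xi)\big)=0
\end{equation}
for all $\varphi\in C_c^\infty(T)$, $\phi\in C_c^\infty(\C^\times)$ and $\Xi\in\wedge^{p-1}L^2(\C)$.
\end{prop}

\begin{proof}
Delete the class of $(1,1)$. The remaining operators~\eqref{real} do not differentiate the first column of $g_1$. The vector $v_1=(1,\dots,1)^t$ is cyclic for $K'$. So there is a matrix $h\in G$ with columns $v_a$ such that $K'v_a\in v_{a+1}+\C v_1$, where $v_{n+1}=0$. Put $h_1=h$ and $h_2=\dots=h_N=K'h$.

The substitution $g_s=h_sl_s^t$ identifies $\LL$ with the set on which the first column of $g_1$ equals $v_1$. It identifies~\eqref{real} with the action induced from a character of $\exp\n^0$. The values of this character on the generators are the entries of $h_s^{-1}h_{s+1}$, where $h_{N+1}=K'h$. They give the functional $\beta$ of the chain $y_a=-a\gamma$, $0\le a<M$, with $\gamma$ slightly less than $1/N$. Indeed, for this chain $j_a=(N+1-a,\,1+\lfloor a/N\rfloor)$.

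We have $p(y)=\sum_{a\ge1}\lfloor\frac{a-1}N\rfloor=p$. The subalgebra $\n^0$ is isotropic and has codimension $\dim\LL^+=p$, so $r(y)\le p$. By Proposition~\ref{euclid} and (K1), the representation in $L^2(\LL^+)$ is $\pi_y$, and we obtain $U:\mathcal F\to L^2(\LL^+)$.

The map $(t,l)\mapsto(th_sl_s^t)_s$ embeds $T\times\LL^+$ as a dense open set in the product of the flag manifolds. Its Jacobian in the frame $g^{-1}dg$ is constant with respect to the Haar measures. So restriction of functions identifies $\HH$ with $L^2(T)\otimes L^2(\LL^+)$, and we put $\mathcal U=1\otimes U$.

Let $\Lambda[\phi]=U(\phi\wedge\Xi)$. On each translate of $\LL$ by $T$, the function $\varphi\otimes\Lambda\in\HH$ is a multiple of the extension $F$ of $\Lambda$ times a character of $\LL$. Such a character commutes with $\n$. By Lemma~\ref{chart} and homogeneity, the product~\eqref{Om} without its first factor annihilates $\varphi\otimes\Lambda$ on $G^N$. Then so does the full product, and Lemma~\ref{top} gives~\eqref{sovrel}.
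\end{proof}

\section{The $Q$-operator}

\subsection{Definition}

Let $\ell(g)$ be the first column of $g$, and $\eta(g)$ the last row of $g^{-1}$. For $y\in\C^{n-1}$ let $\mathrm c(y)$ be the matrix with columns $e_n+\sum y_ie_i,\ e_1,\dots,e_{n-1}$. We need the following properties of the standard intertwining operator $Cf(g)=\int f(g\,\mathrm c(y))\,dy$, see~\cite{Kn,DM3}.

For $\re v<0$ the operator $C$ maps $V(v,\sigma_2,\dots,\sigma_n)$ to $V(\sigma_2,\dots,\sigma_n,v)$. On $U(n)$ it is the right convolution with a finite measure, whose modulus depends only on $\re v$. For $-1<\re v<0$ it is a nonzero multiple of $\tilde C=S_{n-1}\cdots S_1$. Here $S_i$ is the normalized rank one intertwiner, which moves only the $i$-th subspace of the flag. The $S_i$ preserve smooth functions, and they are bounded in $L^2$ and strongly continuous in $v$ for $-1<\re v\le0$. They are unitary for $\re v=0$, and $S_{n-1}=1$ for $v=\sigma_n$.

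For $\re\alpha<0$ define the distribution
\[
\mathsf w_\alpha(x)=\int[k]^{-\alpha}e^{kx-\bar k\bar x}\,\frac{d^2k}{|k|^2}.
\]
It satisfies $\partial_x\mathsf w_\alpha=\mathsf w_{\alpha-1}$. The derivative $\partial_{\bar x}$ lowers $\bar\alpha$ and produces a minus sign. For $-1<\re\alpha<0$ it is a multiple of $[x]^\alpha$, with a nonzero coefficient that is bounded on closed substrips. Put $\alpha_s=v-\sigma_1^{(s)}$ and
\begin{equation}\label{Qdef}
\Q(v)f(g)=\int f(\tilde g_1,\dots,\tilde g_N)\prod_{s=1}^N\mathsf w_{\alpha_s}\big(\eta_{s-1}\,\ell(\tilde g_s)\big)\,dy_s,\qquad\tilde g_s=g_s\,\mathrm c(y_s),
\end{equation}
where $\eta_s=\eta(g_s)$ and $g_0=Kg_N$. This operator maps the magnet $\sigma$ to the magnet $\sigma'$ whose parameters in the site $s$ are $(\sigma_2^{(s)},\dots,\sigma_n^{(s)},\sigma_1^{(s+1)})$. The mirror map exchanges $\ell$ with $\eta$, and $C$ with its adjoint. So it turns $\Q(v)^*$ into a multiple of an operator of the form~\eqref{Qdef}, with the same $\re v$.

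To give~\eqref{Qdef} a meaning, first regard $\eta_0,\dots,\eta_{N-1}$ as independent variables. Let $w=\prod_sw_s(\eta_{s-1},\ell_s)$, where $w_s$ has the homogeneity of $\mathsf w_{\alpha_s}(\eta_{s-1}\ell_s)$. For smooth $f$, the expression $\Theta=C^{\otimes N}(wf)$ is a distribution on $\mathcal Z=(\mathbb P^{n-1}\times\mathrm{Flags})^N$. It depends on $(w,f)$ in a $G^N$-equivariant way. We must restrict it to the submanifold $\mathcal Y=\{\eta_s=\eta(g_s)\}$.

This submanifold is transversal to the $G^N$-orbits. Indeed, a conormal vector to $\mathcal Y$ is a collection of covectors on $\mathbb P^{n-1}$, that is, of nilpotent matrices $\nu_s$. It annihilates the orbit only if $\nu_1=\dots=\nu_N=K^{-1}\nu_1K$. Since the $\kappa_i$ are distinct, this forces $\nu_s=0$.

Write the delta function on $G^N$ as a finite sum $\sum\varphi_J*X^J$, where the $X^J$ are monomials in the generators and $\varphi_J\in C^r_c$ with $r$ as large as we wish. Then
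\begin{equation}\label{res}
\Theta|_{\mathcal Y}=\sum_J(\varphi_J*X^J\Theta)|_{\mathcal Y}.
\end{equation}
The transpose of the map $\Theta\mapsto(\varphi_J*\Theta)|_{\mathcal Y}$ is a direct image under the submersion $G^N\times\mathcal Y\to\mathcal Z$. It takes $C^\infty$ to $C^r$, and $L^2$ to $L^2$. So~\eqref{res} computes the restriction whenever all the $X^J\Theta$ lie in one Sobolev space.

In~\eqref{Qdef} the distribution $w$ is $G^N$-invariant. Therefore $\Q(v)f$ is a distribution which is holomorphic for $\re v<0$ and grows at most polynomially in closed vertical strips.

For $-1<\re v\le0$ let $\tilde\Q^wf$ be the same restriction with $\tilde C$ in place of $C$. By~\eqref{res},
\begin{equation}\label{L2}
\|\tilde\Q^wf\|\le c_f\max_{|J|\le r'}\|X^Jw\|_{L^2}.
\end{equation}
For $w=\prod[\eta_{s-1}\ell_s]^{\alpha_s}$ we write $\tilde\Q(v)$. Inside the strip it is a nonzero multiple of $\Q(v)$. The vector $\tilde\Q(v)f$ is holomorphic there, and it is continuous in $L^2$ up to the boundary $\re v=0$.

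\subsection{Boundedness}

\begin{prop}\label{bound}
There is $\delta_0\in(0,1)$ such that $\Q(v)$ is bounded in $L^2$ for $-\delta_0<\re v<0$, uniformly on closed substrips.
\end{prop}

\begin{proof}
Put $\delta=-\re v$, take $g_1,\dots,g_N\in U(n)$, and replace the kernel by its modulus. By the factorization of $C$, the integral in the site $s$ runs over $\tilde g_s=g_st_sk_{n-1}\cdots k_1$. Here $t_s$ is a diagonal unitary matrix with the Haar measure. The matrix $k_i$ is the rotation in the plane $(i,i+1)$ with sine $r_i$ and cosine $c_i$, taken with the measure $r_i^{\delta-1}dr_i$.

Let $F_{s,i}$ be the span of the first $i$ columns of $g_s$. For $1\le i<n$ put
\[
d_{s,i}=\|\eta_{s-1}|_{F_{s,i}}\|,\qquad d'_{s,i}=\mathrm{dist}\big(\ell(g_s),F_{s-1,i}\big),\qquad h=\prod_{s,i}(d_{s,i}\,d'_{s,i})^{-\delta}.
\]
We show that $|\Q|h\le ch$. The mirror map preserves $h$ up to bounded factors. So the transposed inequality holds too, and the Schur test applies.

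Integrate over the $t_s$ first. For a vector-valued trigonometric polynomial $P$ of bounded degree and small $\varepsilon$, one has $\int\|P\|^{-\varepsilon}\le c(\max\|P\|)^{-\varepsilon}$. In one variable this follows by factoring a component of $P$, and in general by iteration. By H\"older's inequality, for small $\delta$ we may therefore replace each of $|\eta_{s-1}\ell(\tilde g_s)|$, $\tilde d_{s,i}$ and $\tilde d'_{s,i}$ by its maximum over $t$.

In the basis of columns of $g_st_s$, the space $\tilde F_{s,i}$ is spanned by $e_1,\dots,e_{i-1}$ and $f_i=c_ie_i+r_if_{i+1}$, where $f_n=e_n$. So the numbers $\Delta_i=\max_{t_s}\|\eta_{s-1}|_{\tilde F_{s,i}}\|$ satisfy
\[
\Delta_i\ge\mathrm{const}\cdot c_i\max(d_{s,i},\,r_i\Delta_{i+1}),\qquad\Delta_n\ge\mathrm{const}.
\]
Since $N\ge2$, the matrices $t_{s-1}$ and $t_s$ are independent. A maximum is at least the norm of any Fourier coefficient. Hence, up to constants and products of cosines, the three maxima are bounded below by $m_1$, $m_i$ and $d'_{s,i}$, where
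\[
m_n=1,\qquad m_i=\max(d_{s,i},\,r_im_{i+1}).
\]
It remains to integrate $m_1^{-\delta}\prod_im_i^{-\delta}$ in each site. For small $\delta$,
\[
\int_0^1r^{\delta-1}(1-r^2)^{-O(\delta)}\max(d,rm)^{-2\delta}\,dr\le c\,d^{-\delta}m^{-\delta}.
\]
Applying this to $r_1,\dots,r_{n-1}$ in turn gives $c\prod_id_{s,i}^{-\delta}$, as required. The convergent integral agrees with~\eqref{res}, as one sees from the cutoffs used in the next proof.
\end{proof}

\subsection{Commutation with the transfer matrices}

Let $\Gamma_\sigma$ be the closure of the joint graph $\{(f,H_jf,H_j^\dagger f)_j:\ f\in\HH^\infty\}$.

\begin{prop}\label{comm}
For $-\delta_0<\re v<0$ we have $\Q(v)\Gamma_\sigma\subset\Gamma_{\sigma'}$ and $\Q(v)^*\Gamma_{\sigma'}\subset\Gamma_\sigma$. The common kernel of these operators $\Q(v)$ is zero.
\end{prop}

\begin{proof}
By~\eqref{body}, every $f\in V(\sigma)$ satisfies
\begin{equation}\label{tri}
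(L(u)f)\,\ell=(u-\sigma_1+\tfrac{n-1}2)\,\ell f,\qquad\eta\,L(u)f=(u-\sigma_n-\tfrac{n-1}2)\,\eta f .
\end{equation}
This makes the Leibniz rule multiplicative. For homogeneous functions $P(\ell)$ and $P'(\eta)$ we get $L(Pf)=(Lf)(\mathsf MP)$ and $L(P'f)=(\mathsf M'P')(Lf)$, where
\[
\mathsf M_{ij}=\delta_{ij}-\frac{\ell_i\,\partial/\partial\ell_j}{u-\sigma_1+\frac{n-1}2},\qquad
\mathsf M'_{ij}=\delta_{ij}+\frac{\eta_j\,\partial/\partial\eta_i}{u-\sigma_n-\frac{n-1}2}.
\]
Both matrices are normalized $L$-operators, so the same rules hold for quantum minors. We use the first rule before applying $\tilde C$, and the second rule after it, when the last parameter is $v$. For smooth $w$ the cyclicity of the trace gives
\begin{equation}\label{tQ}
t_a(u)\,\tilde\Q^wf=\tilde C^{\otimes N}\tr\big(\wedge^aK\;L_N^{\wedge a}\,(\mathsf Pw_N)\cdots L_1^{\wedge a}\,(\mathsf Pw_1)\big)f\,\Big|_{\mathcal Y},
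\end{equation}
where $\mathsf P=\mathsf M^{\wedge a}\mathsf M'^{\wedge a}$ and the $L_s$ act only on $f$.

Put $x=\eta\ell$. Direct substitution shows that $\mathsf M\mathsf M'[x]^\alpha=[x]^\alpha\cdot1$ for $\alpha=v-\sigma_1$ and $x\ne0$. Hence $\mathsf P[x]^\alpha=[x]^\alpha\cdot1$. The minors of $\mathsf M$ and $\mathsf M'$ are operators of the first order, because their differential parts are matrices of rank one. On the covector $dx$ both have symbols proportional to $\ell\wedge\iota_\eta$, where $\iota_\eta$ is the contraction with $\eta$. Since $(\ell\wedge\iota_\eta)^2=x\,\ell\wedge\iota_\eta$, the coefficient of $\partial_x^2$ in $\mathsf P$ vanishes at $x=0$.

Let $\re v=0$. Take $w_s=\psi\big(|x|/(\varepsilon|\eta||\ell|)\big)[x]^{\alpha_s}$, where $\psi$ vanishes near $0$ and equals $1$ near $\infty$. Then $(\mathsf P-1)w_s$ is supported where $|x|$ is of order $\varepsilon$. It is $O(\varepsilon^{-1})$ there, and so are its derivatives $X^J$, which are tangent to $x=0$. These errors are bounded in $L^2$ and tend weakly to zero. Also $X^Jw$ converges in $L^2$.

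By~\eqref{L2} and~\eqref{tQ}, the smooth vectors $\tilde\Q^wf$ tend to $\tilde\Q(v)f$, and $t_a(u)\tilde\Q^wf$ tends weakly to $\tilde\Q(v)t_a(u)f$ for generic $u$. The same holds for $\bar t_a$. A closed subspace is weakly closed, so
\[
\tilde\Q(v)(f,H_jf,H^\dagger_jf)_j\in\Gamma_{\sigma'}\qquad\text{for }\re v=0 .
\]
A holomorphic function with boundary values in a closed subspace takes all its values in that subspace. With Proposition~\ref{bound} this gives the first inclusion. The mirror map gives the second.

Now let $v=\sigma_n^{(N)}$. Then $\tilde C$ in the site $N$ commutes with functions of $\eta_N$, and the cyclic product opens up:
\[
\tilde\Q(v)=\tilde C_N\,[\eta_{N-1}\ell_N]^{\alpha_N}\cdots\tilde C_1\,[\eta_0\ell_1]^{\alpha_1}.
\]
This operator is unitary. By continuity up to the boundary, the ranges of the $\Q(v)$ in the strip span a dense subspace. By the mirror map the same is true for the $\Q(v)^*$, which is the last claim.
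\end{proof}

\subsection{The operator Baxter equation}

For $0<\delta<\delta_0$ define an operator-valued distribution on $\C^\times$ by
\[
\hat\Q(z)=\int_{\re v=-\delta}[z]^v\,\Q(v)\,dv ,
\]
where the integral includes the sum over $v-\bar v\in\Z$. By Proposition~\ref{bound},
\begin{equation}\label{temp}
\|\hat\Q[\phi]\|\le c\sum_{j+k\le3}\int|\theta^j\bar\theta^k\phi|\,|z|^{-\delta}\,d^2z .
\end{equation}

\begin{prop}\label{bax}
On the domain of $\Gamma_\sigma$ we have $\sum_j(R_j\hat\Q)H_j=0$ and $\sum_j(R_j^\dagger\hat\Q)H_j^\dagger=0$.
\end{prop}

\begin{proof}
Consider one site, with an independent covector $\eta$ and $\mathsf w_\alpha=\mathsf w_\alpha(\eta\ell)$. Apply the second relation~\eqref{tri} to $C(\mathsf w_\alpha f)$ at $u=v+\frac{n-1}2$. Since $\eta(g)\,\ell(g\,\mathrm c(y))=1$, the Leibniz rule gives
\[
\eta(g)\,C\big(\mathsf w_\alpha\,L(v+\tfrac{n-1}2)f\big)=\eta\;C(\mathsf w_{\alpha-1}f).
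\]
For $a+b=n$ put $A_a=C\big(\mathsf w_{\alpha-b}\,L^{\wedge a}(v-\frac b2)f\big)$. The leftmost factor of this minor has the argument $v-b+\frac{n-1}2$. Applying the last identity to that factor, with $v-b$ in place of $v$, we obtain
\[
\iota_{\eta(g)}\,A_a=A_{a-1}\,\iota_\eta .
\]
So on $\mathcal Y$ the operators $\wedge^aK\,A_a^{(N)}\cdots A_a^{(1)}$ form an endomorphism of the complex $(\wedge\C^n,\iota_{\eta_0})$. This complex has a smooth contracting homotopy. Hence the alternating sum of the traces is zero:
\[
\sum_{b=0}^n(-1)^b\,\Q(v-b)\,t_{n-b}(v-\tfrac b2)f=0,\qquad f\in\HH^\infty .
\]
Multiply by $[z]^v$, integrate, and shift the contours inside $\re v<0$. This gives the first equation on $\HH^\infty$. In the antiholomorphic sector the $b$-th term acquires the sign $(-1)^{bN}$, which gives the second equation. Both extend to the closure by~\eqref{temp}.
\end{proof}

\section{Spectrum of the transfer matrices}

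\subsection{Normality}

Let $\mathcal A$ be the closed operator with graph $\Gamma_\sigma$. Let $e_r$ be the spectral projection of $\mathcal A^*\mathcal A$ for the interval $[0,r]$, $r=1,2,\dots$. Let $\mathcal R$ be the $C^*$-algebra generated by the products $\Q(v')^*\Q(v)$ with $v,v'$ in the strip. It is separable, because $\Q(v)$ is holomorphic in norm. By Proposition~\ref{comm} it acts nondegenerately, and it commutes with the bounded operators $e_r$, $h_j=H_je_r$ and $h'_j=H_j^\dagger e_r$.

Decompose $\HH=\int^\oplus\HH_x\,d\mu(x)$ over the centre of $\mathcal R''$. Then $\mathcal R$ generates a factor in almost every $\HH_x$, and the operators $e_r,h_j,h'_j$ act there in its commutant. We use a theorem of Murray and von Neumann~\cite[Theorem 5.5.4]{KR}: if $\sum a_jb_j=0$, where the $a_j$ lie in a factor and the $b_j$ in its commutant, then $\sum a_j\otimes b_j=0$.

Fix a generic $x$. By nondegeneracy, for some $v'$ the distribution $\Q(v')^*\hat\Q(z)$ has a nonzero matrix element $Q(z)$ in $\HH_x$. Proposition~\ref{bax} now gives
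\begin{equation}\label{scal}
\sum_j\langle f',h_jf\rangle\,R_jQ=0,\qquad\sum_j\langle f',h'_jf\rangle\,R_j^\dagger Q=0\qquad(f,f'\in\HH_x).
\end{equation}
Let $f$ be a unit vector in the range of $e_r$, and first take $f'=f$. Since $(e_rh_j)^*=e_rh'_j$, the equations~\eqref{scal} are~\eqref{quant} for some $\tau$. By~\eqref{temp} and the interior estimate, $Q=O(|z|^{-\delta})$ at $0$, and $Q$ grows at most polynomially at $\infty$. So Proposition~\ref{ode} applies.

Next take $f'\perp f$. The constant hamiltonians drop out, so the operators in~\eqref{scal} have order less than $M$. By Proposition~\ref{ode}(b) they vanish. Thus $f$ is a joint eigenvector with eigenvalue $\tau$. Moreover $\tau=\tau(x)$ is determined by $Q$, so it does not depend on $f$ or $r$.

We have shown that on $\bigcup_re_r\HH$ the $H_j$ act as multiplications by functions of $x$, and the $H^\dagger_j$ as multiplications by the conjugate functions. This subspace is dense and invariant under $L^\infty(\mu)$, so it is a joint core for these multiplications. This proves (i). It also shows that $\HH^\infty$ is a joint core for the closures and their adjoints, and that the joint spectral measure $E$ is carried by $\bigcup_\chi\Sigma_\chi$.

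\subsection{Simplicity and completeness}

Transfer $E$ to $L^2(\mathcal X)\otimes\mathcal F$ by Proposition~\ref{sov}. The generators of $T$ are combinations of the $H_j$ and $H_j^\dagger$. Hence $E=\int^\oplus E_\chi\,d\chi$, where $E_\chi$ is carried by the countable set $\Sigma_\chi$ for almost every $\chi$.

Since $\HH^\infty$ is a core, the relation~\eqref{sovrel} may be tested on the range of $E(\Delta)$ for any bounded Borel set $\Delta$. Let $\Delta$, $\varphi$, $\phi$ and $\Xi$ run over suitable countable families. We find that for almost every $\chi$
\[
E_\chi(\{\tau\})\,(\B_\tau\phi\wedge\Xi)=0\qquad\text{for all }\tau\in\Sigma_\chi\text{ and all }\phi,\ \Xi .
\]
So the range of $E_\chi(\{\tau\})$ lies in $\wedge^p\mathcal K_\tau=\C\Phi_\tau$. These ranges span $\mathcal F$, and the $\Phi_\tau$ are mutually orthogonal by Proposition~\ref{orth}. Hence none of the ranges is zero. This proves (iii), and it proves (ii) for almost every $\chi$.

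It remains to prove completeness for every $\chi$. Let $\Phi$ belong to the dense subspace $U^{-1}C_c^\infty(\LL^+)$. In the fibre over $\chi$ the operator $H_j$ acts on $U\Phi$ as a differential operator that is polynomial in $\chi$. So, for any norm on the space of tuples $\tau$,
\[
\|\Phi\|^2\le\sum_{\tau\in\Sigma_\chi,\ |\tau|\le R}|\langle\Phi_\tau,\Phi\rangle|^2+cR^{-2}
\]
for almost every $\chi$, with $c$ locally bounded in $\chi$. Approach a given $\chi$ by such points. By Proposition~\ref{orth} the number of terms stays bounded, and along a subsequence the orthonormal vectors $\Phi_\tau$ converge to vectors of the same kind for the limit point. So the inequality holds at that point too. Letting $R\to\infty$ gives Parseval's identity. The theorem is proved.

\section{Conclusions}

We have diagonalized the transfer matrices of the twisted $SL(n,\C)$ magnet for all $n$ and all $N\ge2$. At fixed Cartan charges the Hilbert space is that of $p$ fermions on the plane, and the spectral decomposition takes the form
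\[
\wedge^pL^2(\C)=\bigoplus_{\tau\in\Sigma_\chi}\wedge^p\ker\B_\tau^\dagger .
\]
The following questions are not answered here.
\begin{itemize}
\item Twists with repeated eigenvalues, in particular $K=1$. Distinct eigenvalues were used for the asymptotics at $z=\infty$, for the cyclic vector in Proposition~\ref{sov}, and for the transversality in Section 5.
\item A closed formula for the kernel of $\mathcal U$, and its relation to the eigenfunctions of the $B$-operator found in~\cite{DV}.
\item A description of $\Sigma_\chi$ by integer quantum numbers.
\end{itemize}

\end{document}
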